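\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Clo}{\underline{C}}
\newcommand{\Chi}{\overline{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}

\title{Secret Communication with Unlimited Public Feedback:\\ The Three-Terminal Capacity Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sender and two receivers use a finite memoryless broadcast channel and unlimited interactive public discussion to establish a common secret in the presence of a passive eavesdropper. The largest achievable rate is the wiretap secret-key capacity, whose characterization is a long-standing open problem. We prove that it is uncomputable: given the rational transition probabilities, no algorithm can approximate it to within any fixed number of bits. This holds in both the source model and the channel model, under strong or weak secrecy, and also when only the two receivers need the key. Hence there is no finite-letter formula with computable cardinality bounds, and no computable hierarchy of converse bounds converges to the capacity.

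We construct channels on which a simple two-phase scheme, specified by a permutation, is optimal up to a negligible error. The converse rests on a new stability theorem for entropies of random samples, with almost linear dependence on the deficit. The eavesdropper's channel is chosen so that finding the best permutation encodes the subgroup tests used to refute the Aldous--Lyons conjecture.
\end{abstract}

\section{Introduction}

Suppose that Alice broadcasts over a noisy medium to Bob and Calvin while an eavesdropper, Eve, listens. The three honest parties may also talk over a public channel for as long as they like. They want to end up with a common secret, either a key or a message chosen by Alice. Maurer showed that public discussion helps even though Eve hears all of it \cite{Maurer}. How much secrecy can be obtained per channel use? Is there a formula that gives the answer from the transition probabilities?

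For packet erasure channels there are exact answers. The group key capacity was found in \cite{Group}. Czap, Prabhakaran, Fragouli and Diggavi \cite{Czap} found secret-message capacities when the public feedback consists of acknowledgments. Such results invite the hope that better schemes and better converses will eventually meet for all memoryless channels.

In this paper we show that they cannot meet in any computable way, already for Alice, Bob and Calvin. From a Turing machine we construct a channel whose capacity is large if the machine halts and small if it does not. Every alphabet is finite, every probability is rational, and the number of terminals is fixed.

The scheme for our channels has two phases. Bob observes a string $A$, Calvin observes a string $B$, and Alice knows both. In the first phase she announces $B\oplus\pi(A)$ for a permutation $\pi$ of the coordinates, so that everyone learns both strings. In the second phase the parties apply privacy amplification. Eve holds random bits and parities of $A$ and $B$, and a good permutation makes many of these redundant.

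The main work is to show that no other protocol does appreciably better, however interactive or nonlinear it is. We first force each receiver to learn the other's string, by making a large payload unusable until he does. This reduces all protocols to one extremal problem for three entropies. We then show that near-optimal solutions of that problem behave like permutations. The error in this statement is almost linear in the distance from optimality, so permutations stay optimal, up to a superpolynomially small term, when Eve's channel is perturbed. Finally, we choose a perturbation that counts fixed points of prescribed words in permutations. Optimizing such counts is undecidable by \cite{AL1,AL2}.

The two-terminal problem is not settled here. Section~\ref{sec:discussion} explains where the third terminal is used.

\section{Related work}

Without feedback, the secrecy capacity of one receiver has a single-letter formula \cite{Wyner,CK78}. Key agreement by public discussion was introduced by Maurer \cite{Maurer} and by Ahlswede and Csisz\'ar \cite{AC}. Csisz\'ar and Narayan added a helper \cite{CN00}, and then solved the multiterminal source model \cite{CN04} and channel model \cite{CN08} when Eve has no observation beyond the discussion and the data of compromised terminals. The case in which Eve has her own observation, called the wiretap secret-key capacity, was left open. Gohari and Anantharam \cite{GA} gave general upper and lower bounds for it. Exact results are known for special families, including tree networks with a fixed linear wiretapper \cite{VCKZ}. Our first phase is an instance of secure omniscience in the sense of \cite{GA,VCKZ}. For secret messages with restricted feedback, see \cite{Czap,Bassi}.

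Earlier undecidability results for capacity concern channels with memory \cite{EPG,Majumdar}, or exact feasibility in networks with an unbounded number of nodes \cite{Li,KY}. We know of no earlier uncomputability result for key agreement with unlimited discussion.

Our source of hardness is the work of Bowen, Chapman, Lubotzky and Vidick \cite{AL1,AL2}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. We use it as a black box. The stability proof uses the Friedgut--Kalai--Naor theorem \cite{FKN}, in a way modeled on Kalai's proof of Arrow's theorem \cite{Kalai}. Stability of Shearer-type inequalities has been studied in a geometric setting in \cite{EFKY}. Our payload construction is an oblivious-transfer correlation in which Eve holds the unchosen string.

\section{Definitions and background}

Logarithms are binary, $h$ is the binary entropy function, and $[n]=\{1,\dots,n\}$.

\subsection{Communication model}

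A channel $W(y_1,y_2,z|x)$ has finite alphabets and is used $n$ times without memory. Alice chooses the input $X_i$. Bob, Calvin and Eve observe $Y_{1,i}$, $Y_{2,i}$ and $Z_i$. The honest parties have independent private randomness. The \emph{view} of a party consists of that randomness and the outputs the party has received. We write $V_0,V_1,V_2$ for the views of Alice, Bob and Calvin.

Before and after each channel use, the honest parties may exchange any finite number of public messages. Each message, and each input $X_i$, is a function of its sender's current view and the earlier messages. The whole transcript $F$ is known to Eve. This is the \emph{channel model}. In the \emph{source model} the inputs are required to be independent and uniform, and the discussion takes place afterwards. The parties then simply observe samples of a fixed joint distribution.

\subsection{Reliability and security}

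We use the most and the least demanding of the usual definitions.

\begin{definition}
$\Clo(W)$ is the supremum of rates $R$ with the following property. For every $\epsilon>0$ and all large $n$, there is a source-model scheme in which the three parties compute keys $K_0,K_1,K_2$ of length $k\ge nR$ from their views and $F$, such that
\[
\Pr\{K_0=K_1=K_2\}>1-\epsilon,\qquad H(K_1|Z^nF)>k-\epsilon .
\]
\end{definition}

\begin{definition}
$\Chi(W)$ is defined in the same way for channel-model schemes in which only Bob and Calvin compute keys, subject to
\[
\Pr\{K_1=K_2\}>1-\epsilon,\qquad H(K_1|Z^nF)>k-\epsilon n .
\]
\end{definition}

By a \emph{secret-key capacity} we mean any variant obtained by choosing the source or channel model, strong or weak secrecy, and whether Alice is a user or only a helper. All of them lie between $\Clo$ and $\Chi$.

\subsection{Subgroup tests}

A \emph{subgroup test} consists of a finite set $\Sigma$ of generators, a finite set $\mathcal K$ of words in the generators and their inverses, and a function $v$ from subsets of $\mathcal K$ to rationals in $[0,1]$. Let $\sigma$ assign a permutation of $[n]$ to each generator, and let $J(x)$ be the set of words in $\mathcal K$ that fix the point $x$. The value of $\sigma$ is $\frac1n\sum_x v(J(x))$. The \emph{sofic value} is its supremum over $n$ and $\sigma$. In \cite{AL1} a test is a distribution over finitely many Boolean challenges, and $v$ is their average.

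\begin{theorem}[\cite{AL1,AL2}]\label{thm:AL}
There is an algorithm that maps a Turing machine to a subgroup test and a rational $\zeta>0$. The sofic value is $1$ if the machine halts, and at most $1-\zeta$ otherwise.
\end{theorem}

\section{Summary of results}\label{sec:summary}

\subsection{Uncomputability}

\begin{theorem}\label{thm:main}
There is an algorithm that, given a Turing machine and a positive integer $g$, outputs a channel $W$ with rational transition probabilities and a rational number $a$ such that
\[
\Clo(W)\ge a+g\ \text{ if the machine halts},\qquad \Chi(W)\le a\ \text{ otherwise}.
\]
\end{theorem}

\begin{corollary}
No algorithm approximates a three-terminal secret-key capacity to within a fixed additive constant. No algorithm lists, for every channel, upper bounds whose infimum is the capacity.
\end{corollary}

An algorithm of the first kind would decide the halting problem. One of the second kind would enumerate the machines that do not halt. Now consider any formula that optimizes a continuous information expression over auxiliary channels with computable alphabet sizes. It can be evaluated by grid search, so it must differ from the capacity on some channel. This applies to inner and outer bounds alike.

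The result carries over to secret messages when Alice has no separate public channel.

\begin{corollary}\label{cor:message}
Consider sending one message to both Bob and Calvin over a memoryless broadcast channel, secretly from Eve. Fix any rule for the public feedback that the receivers may send, from none to unlimited. The resulting secret-message capacity is uncomputable.
\end{corollary}

\subsection{A family of channels}

Let $A,B\in\F_2^m$. A \emph{leak pattern} is the distribution of a random list $\Lambda$ of linear forms in $(A,B)$, with two independent parts. The \emph{base sample} contains each of the $2m$ bits independently with probability $1/2$. The list of \emph{extra forms} is arbitrary. The pattern has \emph{strength} $\tau$ if each bit occurs in some extra form with probability at most $\tau$.

Given a leak pattern and an integer $w$, we define a channel as follows.
\begin{itemize}
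\item The input is $X=(A,B,P,P')$. Here $P=(P_c)_{c\in[m]}$ and $P'=(P'_c)_{c\in[m]}$ are \emph{payloads}, with $P_c,P'_c\in\F_2^w$.
\item The channel draws $\Lambda$ and uniform \emph{decoys} $D_c,D'_c\in\F_2^w$, all independently.
\item Bob receives $A$. For each $c$ he also receives the pair $(P_c,D_c)$ if $B_c=0$, and $(D_c,P_c)$ if $B_c=1$.
\item Calvin receives $B$, and the pairs formed in the same way from $P'_c$, $D'_c$ and $A_c$.
\item Eve receives $Z=(D,D',\Lambda,\Lambda(A,B))$.
\end{itemize}
For $n$ uses we put $N=nm$ and write $A,B,P,D,\Lambda$, and so on, for the concatenations. For a permutation $\pi$ of $[N]$, let $H_\pi$ be the expected rank of Eve's forms after substituting $B_j=A_{\pi(j)}$ for all $j$. Define
\[
\ell=\inf_{n,\pi} H_\pi/n\in[0,m].
\]

\begin{theorem}\label{thm:sandwich}
There are absolute constants $c_1,c_2>0$ such that, for every leak pattern of strength $\tau$ and every $w\ge6$,
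\[
(w+1)m-\ell\ \le\ \Clo\ \le\ \Chi\ \le\ (w+1)m-\ell+m\big(h(3/w)+c_12^{-c_2/\sqrt\tau}\big).
\]
\end{theorem}

The upper bound uses the following inequality. Its left side equals $H_\pi$ when $A$ is uniform and $B_j=A_{\pi(j)}$.

\begin{theorem}\label{thm:rigid}
For every leak pattern of strength $\tau$, every $n$, and every pair $(A,B)$ of $N$-bit strings that is independent of $\Lambda$,
\[
H(\Lambda(A,B)|\Lambda)+N-\tfrac12\big(H(A)+H(B)\big)\ \ge\ n\ell-c_1N2^{-c_2/\sqrt\tau}.
\]
\end{theorem}

It remains to make $\ell$ hard to compute. Let $d(\cdot)$ denote the fraction of points that a permutation moves. For words $u_1,\dots,u_s$ and rational weights $\gamma_1,\dots,\gamma_s$, not all zero, put
\[
\val=\inf_{n,\sigma}\ \sum_{l=1}^s\gamma_l\,d(u_l(\sigma)).
\]

\begin{theorem}\label{thm:words}
From the words and weights one can compute integers $m,e,c_0$ and a rational $\lambda>0$ with the following property. For each rational $t\in(0,1/c_0]$ one can compute a leak pattern on $2m$ bits, with rational probabilities and strength $c_0t$, and a rational $\ell_0$, such that
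\[
|\ell-\ell_0-\lambda t^e\val|\le c_0t^{e+1}.
\]
\end{theorem}

Section~\ref{sec:scheme} proves the lower bound in Theorem~\ref{thm:sandwich}. Section~\ref{sec:converse} proves the upper bound and Theorem~\ref{thm:rigid}. Section~\ref{sec:hard} proves Theorems~\ref{thm:words} and~\ref{thm:main} and Corollary~\ref{cor:message}.

\section{Achievability}\label{sec:scheme}

\subsection{Example}

Take $m=1$ and no extra forms. To tell his payload from the decoy, Bob needs $B$, and Calvin needs $A$. If Alice announces both bits, the key rate is $w$. If she announces $A\oplus B$, both receivers still learn both bits, and one further secret bit survives unless Eve has sampled $A$ or $B$. The rate is then $w+1/4$. Alice could equally well pair the bit $A$ of one use with the bit $B$ of any other use.

Extra forms break this tie. Take $m=2$, and let Eve occasionally obtain $A_1\oplus A_2$ or $B_1\oplus B_2$. If both $A$-bits of one use are paired with the $B$-bits of a single use, then Eve's two sums carry the same information. If the pairing runs around a longer cycle of uses, her sums are dependent only when she collects the whole cycle. The rate therefore depends on the cycle structure of the pairing.

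\subsection{Detailed description}

Fix $n$ and $\pi$. The inputs are uniform.
\begin{enumerate}
\item \emph{Reconciliation.} For each block of $n$ uses, Alice announces $B_j\oplus A_{\pi(j)}$ for all $j\in[N]$. She also announces $P\oplus P'$.
\item \emph{Privacy amplification.} The parties hash the strings $(A,P)$ of many independent blocks to a key.
\end{enumerate}

\subsection{Analysis}

The first announcement gives $B$ to Bob and $A$ to Calvin. They can then select $P$ and $P'$ from their pairs, and the second announcement gives $P$ to Calvin. So all three know $(A,P)$ without error.

The string $P$ is uniform and independent of $(A,F,Z^n)$. Given $F$, the string $A$ is uniform, and $\Lambda(A,B)$ is an affine function of $A$ of expected rank $H_\pi$. Hence
\[
H(A,P|Z^nF)=wN+N-H_\pi .
\]
Privacy amplification achieves this number of key bits per block with strong secrecy \cite{CN04,BBCM}. Dividing by $n$ and optimizing over $n$ and $\pi$ gives $\Clo\ge(w+1)m-\ell$.

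\section{Converse}\label{sec:converse}

\subsection{Proof of the upper bound in Theorem~\ref{thm:sandwich}}

Consider a sequence of schemes for $\Chi$ with $n\to\infty$ and $\epsilon\to0$. Since $\ell\le m$, we may assume $k\ge wN$. The first lemma limits the correlation between Bob and the other two parties. The second says that Bob must learn $B$. Both are proved in Appendix~\ref{app:protocol}.

\begin{lemma}\label{lem:cut}
Every protocol satisfies $I(V_0V_2;V_1|AF)\le wN$ and $I(V_0V_2;V_1|ABPF)=0$.
\end{lemma}

\begin{lemma}\label{lem:learn}
We have $k=O(n)$, $H(K_1|ABPF)=o(n)$, and $H(B|V_1F)\le Nh(3/w)+o(n)$.
\end{lemma}

Put $Q=(F,D,D')$. No honest party observes anything that depends on $\Lambda$, so $\Lambda$ is independent of $(A,B,P,Q)$. Therefore
\begin{align*}
k-o(n)&\le H(ABP|Z^nF)\\
&=H(ABP|Q)-H(\Lambda(A,B)|\Lambda Q)\\
&\le H(A|Q)+H(BP|AF)-H(\Lambda(A,B)|\Lambda Q).
\end{align*}
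The pair $(B,P)$ is a function of $(V_0,F)$. Also $A$ is part of $V_1$, and $P$ is a function of $(V_1,B)$. By Lemmas~\ref{lem:cut} and~\ref{lem:learn},
\[
H(BP|AF)=I(BP;V_1|AF)+H(B|V_1F)\le wN+Nh(3/w)+o(n).
\]
Fano's inequality gives $H(K_2|Z^nF)\ge k-o(n)$, so the same argument applies to Calvin, with $H(B|Q)$ in place of $H(A|Q)$. Averaging the two bounds,
\[
k\le wN+\tfrac12\big(H(A|Q)+H(B|Q)\big)-H(\Lambda(A,B)|\Lambda Q)+Nh(3/w)+o(n).
\]
Apply Theorem~\ref{thm:rigid} to the law of $(A,B)$ given each value of $Q$, and divide by $n$. This gives the upper bound. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:rigid}}

Let $T,U\subseteq[N]$ be the base samples of $A$ and $B$, and let $\mathcal O=(T,U,A_T,B_U)$. Define the \emph{deficit} $\delta_0$ by
\begin{equation}\label{eq:deficit}
\delta_0N=H(A_TB_U|TU)+N-\tfrac12\big(H(A)+H(B)\big)-\tfrac34N .
\end{equation}
A \emph{matching} is a set of pairs $(i,j)$, joining $A_i$ to $B_j$, in which no bit occurs twice. For a permutation $\pi$, let
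\[
M^\pi=\{(\pi(j),j): j\notin U,\ \pi(j)\notin T\}
\]
be the pairs that the base sample misses. For a matching $M$, write $A_M=(A_i)_{(i,j)\in M}$. Let $\Xi$ consist of the unsampled bits outside $M$ and the sums $A_i\oplus B_j$ for $(i,j)\in M$.

The next lemma is the stability statement. It is proved in Appendix~\ref{app:matching}. The constants in $O(\cdot)$ are absolute, here and in that appendix.

\begin{lemma}\label{lem:matching}
We have $\delta_0\ge0$. Suppose $\delta_0\le\delta\le1/4$ and $\delta>0$. Then there are a random permutation $\pi$, with $(A,B,\pi)$ independent of $(T,U)$, and a matching $M$ of unsampled bits that is a function of $\mathcal O$, such that
\[
\E|M^\pi\setminus M|=O\big(\delta N\log\tfrac1\delta\big),\qquad
\E|M|-H(A_M|\mathcal O\,\Xi)=O\big(\delta N\log^2\tfrac1\delta\big).
\]
\end{lemma}

Let $\mathcal E$ be the list of extra forms, taken independent of everything in the lemma. The left side of Theorem~\ref{thm:rigid} equals
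\begin{equation}\label{eq:split}
\tfrac34N+\delta_0N+H(\mathcal E(A,B)|\mathcal O\mathcal E).
\end{equation}
If $\delta_0>1/4$, this exceeds $N\ge n\ell$ and we are done. Otherwise apply Lemma~\ref{lem:matching} with $\delta=\delta_0$, or with $\delta\downarrow0$ if $\delta_0=0$.

For a matching $M$, give both bits of each pair the same variable and set all other bits to zero. Let $\rk(M)$ be the rank of $\mathcal E$ after this substitution. For every fixed $\pi$,
\[
H_\pi=\tfrac34N+\E\rk(M^\pi).
\]
Call a pair \emph{touched} if one of its bits occurs in $\mathcal E$. This has probability at most $2\tau$. Removing a pair from a matching deletes one column of the substituted forms. It lowers the rank by at most one, and not at all if the pair is untouched. Since $\pi$ is independent of $(T,U,\mathcal E)$,
\begin{equation}\label{eq:rank}
\E\rk(M)\ge\E\rk(M^\pi)-2\tau\,\E|M^\pi\setminus M|\ge n\ell-\tfrac34N-O\big(\tau\delta N\log\tfrac1\delta\big).
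\end{equation}

Let $M_0\subseteq M$ be the touched pairs. Given $(\mathcal O,\Xi,\mathcal E)$, the string $\mathcal E(A,B)$ is an affine function of $A_{M_0}$ of rank $\rk(M)$. Its entropy is therefore at least $\rk(M)-(|M_0|-H(A_{M_0}))$, with entropies taken under this conditioning. Order the pairs of $M$. By the chain rule,
\[
|M_0|-H(A_{M_0})\le\sum_{f\in M_0}\big(1-H(A_f|A_{<f})\big),
\]
where $A_{<f}$ denotes the $A$-bits of all earlier pairs of $M$. Each term is nonnegative, does not depend on $\mathcal E$, and is included with probability at most $2\tau$. Thus
\[
H(\mathcal E(A,B)|\mathcal O\mathcal E)\ge\E\rk(M)-2\tau\big(\E|M|-H(A_M|\mathcal O\,\Xi)\big).
\]
Together with \eqref{eq:rank} and Lemma~\ref{lem:matching}, this bounds \eqref{eq:split} from below by
\[
n\ell+N\big(\delta_0-c\,\tau\delta_0\log^2(1/\delta_0)\big)
\]
for an absolute constant $c$. The bracket is negative only if $\log(1/\delta_0)>1/\sqrt{c\tau}$. In that case its magnitude is $O(\sqrt{\delta_0})=O(2^{-1/(2\sqrt{c\tau})})$. \hfill$\square$

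\section{Encoding the halting problem}\label{sec:hard}

\subsection{The leak pattern}

Fix words $u_l$ and weights $\gamma_l$, and put $\Gamma=\max_l|\gamma_l|$. Pad the words with identity letters to a common length $r\ge2$, and put $L=2r-1$. We call the $m$ positions within one channel use \emph{colors}, and number them $1,\dots,m$ in any order. There is a \emph{master} color for each generator, and one more master $o$. Each word has its own $2r$ \emph{path} colors $b_1,\dots,b_{2r}$.

A permutation of the $N$ bits that preserves colors is a tuple $(\pi_c)$ of permutations of $[n]$. It pairs bit $c$ of $A$ in use $x$ with bit $c$ of $B$ in use $\pi_c(x)$. To the word $u_l$ we associate
\begin{equation}\label{eq:omega}
\omega_l=(\pi_{b_1}^{-1}\pi_{b_{2r}})(\pi_{b_{2r-1}}^{-1}\pi_{b_{2r-2}})\cdots(\pi_{b_3}^{-1}\pi_{b_2}).
\end{equation}
For a generator $y$, put $\sigma_y=\pi_o^{-1}\pi_y$. Then $\sigma_y^{-1}=\pi_y^{-1}\pi_o$, and the identity is $\pi_o^{-1}\pi_o$. So we can assign a master $c^*$ to each path color $c$ in such a way that replacing every $\pi_c$ by $\pi_{c^*}$ turns $\omega_l$ into $u_l(\sigma)$.

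Put $\eta=t^3$. In each channel use, Eve's extra forms are drawn by the following independent choices.
\begin{enumerate}
\item \emph{Color marks.} Each of $A_c$ and $B_c$ is revealed with probability $ct$.
\item \emph{Path edges.} For each word, every sum $A_{b_{2j-1}}\oplus A_{b_{2j}}$ with $j\le r$, and every sum $B_{b_{2j}}\oplus B_{b_{2j+1}}$ with $j<r$, is revealed with probability $\eta$.
\item \emph{Master edges.} For each path color $c$, the sum $A_c\oplus A_{c^*}$ is revealed with probability $\eta^L$.
\item \emph{Probes.} A probe on $\{c,c'\}$ with coefficient $\theta\in[-1,1]$ reveals each of $B_c$ and $B_{c'}$ with probability $\eta$, and both together with probability $(1+\theta)\eta^2$. For each word $u_l$ there is a probe on $\{b_1,b_{2r}\}$ with $\theta=\gamma_l/\Gamma$. For each path color $c$ there is a probe on $\{c,c^*\}$ with $\theta=4^{2-2r}$.
\end{enumerate}
The strength is $O(t)$. In this section and in Appendix~\ref{app:hard}, the constants in $O(\cdot)$ can be computed from the words and weights, and do not depend on $n$, $\pi$ or $t$.

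\subsection{Analysis}

Let $\ell_0$ be the value of $H_\pi$ for $n=1$ and the identity permutation. It is a computable rational. Put $\lambda=4^{-2r}/\Gamma$. The following lemmas are proved in Appendix~\ref{app:hard}.

\begin{lemma}\label{lem:colors}
For $t$ below a computable threshold, every permutation $\pi$ can be replaced by a color-preserving $\pi'$ with $H_{\pi'}\le H_\pi$.
\end{lemma}

\begin{lemma}\label{lem:expand}
If $\pi$ preserves colors, then
\[
\frac{H_\pi}{n}=\ell_0+\lambda\eta^{L+2}\Big(\sum_l\gamma_l\,d(\omega_l)+\Gamma\sum_{\text{path colors }c}d(\pi_{c^*}^{-1}\pi_c)+O(t)\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:linear}
From a subgroup test one can compute words, weights and a rational $v_0$ such that the sofic value equals $v_0-\val$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:words}]
Each path color occurs exactly once in the products \eqref{eq:omega}. The Hamming distance between permutations is invariant under multiplication on either side. So replacing $\pi_c$ by $\pi_{c^*}$ changes $\sum_l\gamma_ld(\omega_l)$ by at most $\Gamma d(\pi_{c^*}^{-1}\pi_c)$. The two sums in Lemma~\ref{lem:expand} therefore add up to at least $\sum_l\gamma_ld(u_l(\sigma))$, with equality when $\pi_c=\pi_{c^*}$ for all $c$. Every assignment $\sigma$ arises in this way. By Lemma~\ref{lem:colors}, the theorem follows with $e=3(L+2)$.
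\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:AL} and Lemma~\ref{lem:linear} give words and weights with $\val=v_0-1$ if the machine halts, and $\val\ge v_0-1+\zeta$ otherwise. Apply Theorem~\ref{thm:words} and put $G=\lambda t^e\zeta$. Choose $t$, and then $w$, so that
\[
c_0t^{e+1}+mc_12^{-c_2/\sqrt{c_0t}}\le G/4,\qquad m\,h(3/w)\le G/4 .
\]
Such values exist and can be found by search. Put $a_0=(w+1)m-\ell_0-\lambda t^e(v_0-1)$. By Theorem~\ref{thm:sandwich}, $\Clo\ge a_0-G/4$ if the machine halts, and $\Chi\le a_0-G/2$ otherwise.

Finally, take $\lceil4g/G\rceil$ independent copies of the channel in parallel. This multiplies $\Clo$ by the number of copies. It multiplies $\Chi$ by at most that number, because parallel uses can be simulated one after another.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:message}]
Add to our channel a noiseless component of $2(w+1)m$ bits per use that everyone receives, including Eve. Only Alice speaks in the scheme of Section~\ref{sec:scheme}. This component can carry her announcements and the message encrypted with the key, each one block late. So the lower bound of Theorem~\ref{thm:sandwich} holds without feedback. The upper bound holds under any public feedback, since the new component is a form of public discussion and a uniform secret message is a key. The proof of Theorem~\ref{thm:main} now applies unchanged.
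\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{The role of the third terminal}

Bob's side information rewards a protocol for keeping $H(A|Q)$ large. Calvin's rewards it for keeping $H(B|Q)$ large. Eve's observation rewards it for making $A$ and $B$ depend on each other. Together these three terms force a permutation. With one receiver, one of the two positive terms is missing, and Alice can simply announce the other string. Our argument therefore says nothing about the two-terminal capacity of \cite{Maurer,AC}.

\subsection{Scope}

The alphabets grow with the Turing machine. We do not exhibit a single channel whose capacity is an uncomputable number. We also do not exclude formulas whose auxiliary variables have no computable cardinality bound, although no algorithm could evaluate such a formula. Exact results for restricted classes, such as those of \cite{Group,Czap,VCKZ}, are unaffected. Theorem~\ref{thm:main} shows that some restriction is unavoidable.

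\appendices

\section{Proofs of Lemmas~\ref{lem:cut} and~\ref{lem:learn}}\label{app:protocol}

\subsection{Proof of Lemma~\ref{lem:cut}}

This is the usual induction for the channel model \cite{Maurer,AC}. Let $S_i$ be either the $A$-part or the $(A,B,P)$-part of the input $X_i$. We track $I(V_0V_2;V_1|G)$, where $G$ consists of the public messages and the $S_i$ so far. It starts at zero. A public message is a function of $G$ and one side's views, so adding it to $G$ does not increase this quantity.

Consider channel use $i$. The input $X_i$ is a function of $(V_0,G)$. Given $(V_0,V_2,G)$, Calvin's new output depends only on his fresh decoys, so it is independent of $(V_1,Y_{1,i})$ and may be dropped. The new value is
\[
I(V_0V_2;V_1|G S_i)+I(V_0V_2;Y_{1,i}|G S_iV_1).
\]
The first term is at most the old value, since $S_i$ is a function of $(V_0,G)$. The second equals $H(Y_{1,i}|GS_iV_1)-wm$, because Bob's decoys have entropy $wm$. It is at most $wm$ for the first choice of $S_i$, and zero for the second. Summing over $i$ proves the lemma. \hfill$\square$

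\subsection{Proof of Lemma~\ref{lem:learn}}

By Fano's inequality and Lemma~\ref{lem:cut},
\[
H(K_1|ABPF)\le H(K_1|V_2F)+I(V_1;V_2|ABPF)\le1+\epsilon k .
\]
Hence $k-\epsilon n\le H(K_1)\le(w+2)N+1+\epsilon k$. This gives the first two claims.

Draw $(\tilde B,\tilde P)$ from the conditional law of $(B,P)$ given $(V_1,F)$, independently of everything else. Then $(V_1,F,\tilde B,\tilde P)$ has the same law as $(V_1,F,B,P)$. In particular $H(K_1|A\tilde B\tilde PF)=o(n)$. Moreover, $\tilde P_j$ is the entry that $\tilde B_j$ selects in Bob's $j$th pair. It equals $P_j$ if $\tilde B_j=B_j$, and $D_j$ otherwise.

Let $\rho N$ be the expected Hamming distance between $B$ and $\tilde B$. Since Eve knows $D$,
\[
wN-o(n)\le H(K_1|FD)\le H(AB\tilde B)+H(\tilde P|B\tilde BD)+o(n)\le3N+w(1-\rho)N+o(n).
\]
Thus $\rho\le3/w+o(1)$. Finally, $H(B|V_1F)=H(B|V_1F\tilde B)\le H(B\oplus\tilde B)\le Nh(\rho)$. \hfill$\square$

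\section{Proof of Lemma~\ref{lem:matching}}\label{app:matching}

Here we write bits as signs $\pm1$, so sums of bits become products. A \emph{$p$-sample} contains each index of $[N]$ independently with probability $p$. Samples are independent of $(A,B)$. Entropies and posterior means are always conditioned on the samples, and entropies are then averaged over them.

\subsection{Entropies of samples}

Let $T$ be a $p$-sample and $U$ an independent $q$-sample, and put $\Phi(p,q)=H(A_TB_U)$. Differentiating gives
\[
\partial_q\Phi=\sum_jH(B_j|A_TB_{U\setminus j}).
\]
This is nonincreasing in $q$. So $\Phi$ is concave in $q$, and likewise in $p$.

Put $\Delta=2N-H(A)-H(B)$ and $\Psi=\Phi-(p+q-pq)N+\Delta$. Then $\Psi$ is concave in each variable. Its values at the corners are
\[
\Psi(0,0)=\Delta,\quad\Psi(1,0)=N-H(B),\quad\Psi(0,1)=N-H(A),\quad\Psi(1,1)\ge\Delta/2 .
\]
Hence $\Psi\ge0$ everywhere and $\Psi(\frac12,\frac12)\ge5\Delta/8$. By \eqref{eq:deficit}, $\Psi(\frac12,\frac12)=\delta_0N+\Delta/2$. Therefore $0\le\Delta\le8\delta_0N$ and $\Psi(\frac12,\frac12)\le5\delta_0N$. A nonnegative concave function on $[0,1]$ is at most twice its value at $1/2$. Using this in each variable gives $\Psi\le20\delta N$, and so
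\[
\Phi(p,q)=(p+q-pq)N+O(\delta N)\qquad\text{for all }p,q .
\]
From now on $q\in\{\frac12,\frac34\}$. By concavity, $\partial_q\Phi$ lies between the slopes of the chords over $[0,q]$ and $[q,1]$. This gives the first line below, and the others follow by substitution:
\begin{align}
\sum_jH(B_j|A_TB_{U\setminus j})&=(1-p)N+O(\delta N),\label{eq:slope}\\
\E\sum_{j\notin U}H(B_j|A_TB_U)-H(B|A_TB_U)&=O(\delta N),\label{eq:tc}\\
I(A_T;A_{T^c}|B_U)&=O(\delta N),\label{eq:indep}\\
\E|U^c|-H(B|B_U)&=O(\delta N).\label{eq:unif}
\end{align}
The hypothesis is symmetric, so everything we prove also holds with $A$ and $B$ exchanged.

\subsection{Most bits are either known or unbiased}

Put $\mu_j(T,U)=\E[B_j|A_TB_{U\setminus j}]$ and $a_j(T,U)=\one\{|\mu_j(T,U)|>1/2\}$. We claim that
\begin{align}
\sum_j\E(\mu_j-a_jB_j)^2&=O(\delta N),\label{eq:aon}\\
\sum_j\E a_j&=pN+O(\delta N),\label{eq:mean}\\
\sum_j\Pr\{a_j(T,U)+a_j(T^c,U)\ne1\}&=O(\delta N).\label{eq:comp}
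\end{align}
Furthermore, for nested samples $T\subseteq T'$ and $U\subseteq U'$, with $U$ a $q$-sample,
\begin{equation}\label{eq:mono}
\sum_j\Pr\{a_j(T,U)=1,\ a_j(T',U')=0\}=O(\delta N).
\end{equation}

To prove these, define
\[
\varphi(x)=1-h\Big(\frac{1+x}2\Big)=\sum_{i\ge1}\frac{x^{2i}}{2i(2i-1)\ln2},\qquad\psi(x)=x^2-\varphi(x).
\]
The coefficients are positive and sum to one, and the first lies between $1/2$ and $3/4$. Hence $\varphi(x)\ge x^2/2$ and $\psi(x)\ge x^2(1-x^2)/4$. In particular,
\begin{equation}\label{eq:psi}
(1-a_j)\mu_j^2+a_j(1-\mu_j^2)=O(\psi(\mu_j)).
\end{equation}
Let $\mu'_j,a'_j$ be the quantities for $(T^c,U)$. Put
\[
\xi_j=(B_j-\mu_j-\mu'_j)^2+\psi(\mu_j)+\psi(\mu'_j),\qquad\Omega=\E\sum_{j\notin U}\xi_j .
\]
The expression $\xi_j$ vanishes only if one of $\mu_j,\mu'_j$ is $0$ and the other is $B_j$. By compactness,
\begin{equation}\label{eq:compact}
\one\{a_j+a'_j\ne1\}=O(\xi_j).
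\end{equation}
Since $\E B_j\mu_j=\E\mu_j^2$, and likewise for $\mu'_j$, we have
\[
\E\xi_j=1-\E\varphi(\mu_j)-\E\varphi(\mu'_j)+2\E\mu_j\mu'_j .
\]
Applying \eqref{eq:slope} at rates $p$ and $1-p$ gives
\begin{equation}\label{eq:Omega}
\Omega=2\,\E\sum_{j\notin U}\mu_j\mu'_j+O(\delta N).
\end{equation}

We bound the cross term using two facts. First, for every random variable $G$,
\begin{equation}\label{eq:transport}
\E\sum_{j\notin U}\E[\mu_j|GB_U]^2\le2I(A_T;G|B_U)+O(\delta N).
\end{equation}
To see this, draw $\hat B$ from the law of $B$ given $(A_T,B_U)$, independently of everything else. Then $\E[\mu_j|GB_U]=\E[\hat B_j|GB_U]$. As $x^2\le2\varphi(x)$, the left side of \eqref{eq:transport} is at most $2(\E|U^c|-H(\hat B|GB_U))$. Now use \eqref{eq:unif} and $I(\hat B;G|B_U)\le I(A_T;G|B_U)$. The same bound holds for $\mu'_j$ and $A_{T^c}$.

Second, draw $\tilde a$ from the law of the vector $a'$ given $(A_T,B_U)$, independently of everything else. Then $(A_T,B_U,\tilde a)$ has the same law as $(A_T,B_U,a')$. By \eqref{eq:psi} and \eqref{eq:compact},
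\begin{align*}
\E\sum_{j\notin U}\tilde a_j\mu_j^2&\le\E\sum_{j\notin U}\tilde a_ja_j+O(\Omega)=O(\Omega),\\
\E\sum_{j\notin U}(1-\tilde a_j)\mu_j'^2&\le\E\sum_{j\notin U}\big((1-\tilde a_j)(1-a_j)+a_ja'_j\big)+O(\Omega)=O(\Omega).
\end{align*}
The variable $\tilde a$ also carries little information. By conditional independence and \eqref{eq:indep},
\[
I(A_T;A_{T^c}\tilde a|B_U)\le I(A_T;A_{T^c}|B_U)+I(A_T;a'|B_U)=O(\delta N).
\]

Now split the cross term according to $\tilde a$:
\[
\E\sum_{j\notin U}\mu_j\mu'_j=\E\sum_{j\notin U}\tilde a_j\mu_j\,\E[\mu'_j|A_TB_U]+\E\sum_{j\notin U}(1-\tilde a_j)\mu'_j\,\E[\mu_j|A_{T^c}\tilde aB_U].
\]
By Cauchy--Schwarz and \eqref{eq:transport}, each sum is $O(\sqrt{\Omega\delta N})$. Then \eqref{eq:Omega} gives $\Omega=O(\delta N)$. The variable $\xi_j$ does not depend on whether $j\in U$, so $\sum_j\E\xi_j=O(\delta N)$ as well.

The four claims follow. Equation \eqref{eq:comp} is immediate from \eqref{eq:compact}. Equation \eqref{eq:aon} follows from \eqref{eq:psi}, since $B_j$ has conditional variance $1-\mu_j^2$. Equation \eqref{eq:mean} follows from \eqref{eq:slope} and $|a_j-\varphi(\mu_j)|=O(\psi(\mu_j))$. For \eqref{eq:mono}, further conditioning reduces the variance, so
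\[
\E\big[a_j(T,U)(B_j-\mu_j(T',U'))^2\big]\le\E\big[a_j(1-\mu_j^2)\big].
\]
The square on the left is at least $1/4$ when $a_j(T',U')=0$.

\subsection{A single bit of $A$ decides whether $B_j$ is known}

Partition $[N]$ into cells $T_1,\dots,T_6$, choosing the cell of each index independently and uniformly. For $I\subset[6]$ write $T_I=\bigcup_{k\in I}T_k$. Let $U$ and $U^\circ$ be independent $\frac12$-samples.

Let $\mathcal G_j$ be the event that there is a cell $k^*$ with
\[
a_j(T_I,U^\circ)=\one\{k^*\in I\}\quad\text{for all nonempty proper }I\subset[6].
\]
We first show that $\sum_j\Pr\{\mathcal G_j^c\}=O(\delta N)$. By \eqref{eq:comp} and \eqref{eq:mono}, apart from an expected $O(\delta N)$ indices $j$, the map $I\mapsto a_j(T_I,U^\circ)$ is monotone and takes opposite values on complementary sets. For such $j$, at most one cell has $a_j(T_k,U^\circ)=1$. By \eqref{eq:mean}, the expected number of such cells, summed over $j$, is $N+O(\delta N)$. So, apart from another $O(\delta N)$ indices, there is exactly one such cell $k^*$. Monotonicity and complementarity then give $\mathcal G_j$.

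Fix $j$ and the values of $(A,B,U^\circ)$, and let $\varepsilon_j$ be the conditional probability of $\mathcal G_j^c$. Regard $f=2a_j(\cdot,U^\circ)-1$ as a Boolean function of a uniform subset of $[N]$, and let $w_i$ be its Fourier weight at level $i$. The cell labels are exchangeable, so $k^*$ is uniform given $\mathcal G_j$. Hence
\[
|\E f|\le\varepsilon_j,\qquad\E\big[f(T_{\{1,2,3\}})f(T_{\{1,2,4\}})\big]\ge\tfrac13-2\varepsilon_j .
\]
The two arguments are uniform sets with correlation $1/3$ in each coordinate. The second expectation therefore equals $\sum_i3^{-i}w_i\le\varepsilon_j^2+w_1/3+(1-w_1)/9$. It follows that $w_1\ge1-14\varepsilon_j$.

The Friedgut--Kalai--Naor theorem \cite{FKN} states that a function $\{\pm1\}^N\to\{\pm1\}$ with $w_1\ge1-\varepsilon$ agrees with a coordinate function, or with its negative, outside a fraction $O(\varepsilon)$ of inputs. So there is an index $i$ such that, with probability $1-O(\varepsilon_j)$, the event $\mathcal G_j$ holds and $a_j(T_I,U^\circ)$ equals $\one\{i\in T_I\}$ for all $20$ triples $I$, or else the same is true with $\one\{i\notin T_I\}$.

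The second pattern is incompatible with $\mathcal G_j$, as one sees from a triple that avoids both $k^*$ and the cell of $i$. It can therefore arise only when $\varepsilon_j$ exceeds an absolute constant, and then any index will do. In the first pattern, $k^*$ is the cell of $i$. We obtain an index $\iota(j)$, a function of $(A,B,U^\circ)$, whose cell is $k^*$ with probability $1-O(\varepsilon_j)$.

Next we replace $U^\circ$ by $U$. By \eqref{eq:mono} and \eqref{eq:mean}, both $a_j(T_I,U^\circ)$ and $a_j(T_I,U)$ agree with $a_j(T_I,U\cup U^\circ)$ apart from an expected $O(\delta N)$ indices. With \eqref{eq:aon}, this gives, for every nonempty proper $I$,
\begin{equation}\label{eq:dictator}
\sum_j\E\big(\mu_j(T_I,U)-B_j\one\{\iota(j)\in T_I\}\big)^2=O(\delta N).
\end{equation}

\subsection{The matching}

Take $T=T_{\{1,2,3\}}$ and $U$ as the base samples. For $i\notin T$ put $\nu_i=\E[A_i|\mathcal O]$, and write $\mu_j$ for $\mu_j(T,U)$. Call an unsampled bit \emph{open} if its posterior mean has magnitude at most $0.01$. Call an open bit \emph{crowded} if, for some other open bit of the same string, their product has posterior mean of magnitude at least $0.8$.

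The expected number of crowded bits is $O(\delta N)$. Indeed, expand $H(B|\mathcal O)$ in \eqref{eq:tc} by the chain rule. Each open bit with an earlier such partner contributes at least $h(0.495)-h(0.1)$ to the left side. Using both orders of the indices covers all crowded bits of $B$. The same argument applies to $A$.

Let $M$ consist of all pairs $(i,j)$ of open, uncrowded bits with $|\E[A_iB_j|\mathcal O]|\ge0.9$. It is a function of $\mathcal O$. It is a matching, because two bits that both have correlation at least $0.9$ in magnitude with a third bit have correlation at least $0.8$ in magnitude with each other.

Let $\mathcal B$ be the set of $i\notin T$ such that $A_i$ is crowded, or is not open and has $\nu_iA_i<0.99$. By \eqref{eq:aon} for the string $A$, we have $\E|\mathcal B|=O(\delta N)$. We must rule out that $\iota$ sends many indices into this small set. We claim that
\begin{equation}\label{eq:avoid}
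\sum_j\Pr\{j\notin U,\ \iota(j)\in\mathcal B\}=O\big(\delta N\log\tfrac1\delta\big).
\end{equation}

Put $G=(\mathcal B,A_{\mathcal B})$. It can be described by $N$ ternary symbols, of which $O(\delta N)$ are nonblank in expectation, so $H(G)=O(\delta N\log\frac1\delta)$. Put $\mathcal O^+=(\mathcal O,T_4,A_{T_4})$ and $g_j=\E[B_j|\mathcal O^+G]$. By \eqref{eq:tc} at $p=2/3$ and subadditivity,
\[
\E\sum_{j\notin U}I(B_j;G|\mathcal O^+)\le O(\delta N)+I(B;G|\mathcal O^+)\le O(\delta N)+H(G).
\]
Pinsker's inequality and \eqref{eq:dictator} now give
\[
\E\sum_{j\notin U}\big(g_j-B_j\one\{\iota(j)\in T\cup T_4\}\big)^2=O\big(\delta N\log\tfrac1\delta\big).
\]
The set $\mathcal B$ is a function of $(A,B,T,U)$, and $G$ already reveals $A_{\mathcal B}$. So $g_j$ does not depend on $T_4\cap\mathcal B$. Condition on $(A,B,U^\circ,T,U,T_4\setminus\mathcal B)$. If $\iota(j)\in\mathcal B$, then $g_j$ is fixed while the indicator is a Bernoulli variable of mean $1/3$. The square then has mean at least $2/9$. This proves \eqref{eq:avoid}.

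Call $j$ \emph{eligible} if $j\notin U$ and $i=\iota(j)\notin T$. Call an eligible $j$ \emph{good} if
\[
|\mu_j|\le0.01,\qquad B_j\,\mu_j(T\cup\{i\},U)\ge0.99,\qquad i\notin\mathcal B,\qquad B_j\text{ is not crowded}.
\]
The expected number of eligible indices that are not good is $O(\delta N\log\frac1\delta)$. For the first condition this follows from \eqref{eq:dictator}. It also follows for the second, since $\iota$ is independent of $(T,U)$, and the law of $T\cup\{i\}$ given $i\notin T$ is the law of $T$ given $i\in T$. The last two conditions were treated above.

Suppose $j$ is good. Let $x,y$ be the realized values of $A_i,B_j$. Put $\alpha=\Pr\{A_i=x|\mathcal O\}$ and $\beta=\E[yB_j|\mathcal O,A_i=x]\ge0.99$. Then
\[
0.01\ge y\mu_j\ge\alpha\beta-(1-\alpha),
\]
so $\alpha<0.51$. As $i\notin\mathcal B$, the bit $A_i$ must be open, and thus $\alpha\ge0.495$. Consequently
\[
xy\,\E[A_iB_j|\mathcal O]=2\alpha\beta-y\mu_j>0.9 .
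\]
So $(i,j)\in M$, and the sign of $\E[A_iB_j|\mathcal O]$ predicts $A_iB_j$ correctly.

\subsection{The permutation}

Given $(A,B,U^\circ)$, let $p_j$ be the probability that $j$ is eligible but not good. Suppose $\iota(j)=\iota(j')$ with $j\ne j'$. Both indices are eligible with probability $1/8$. They cannot both be good, since $M$ is a matching, so $p_j+p_{j'}\ge1/8$. Thus $\iota$ is injective on $\{j:p_j<1/16\}$. This set omits $O(\delta N\log\frac1\delta)$ indices in expectation.

Extend this restriction of $\iota$ to a permutation $\pi$, as a function of $(A,B,U^\circ)$. Then all but an expected $O(\delta N\log\frac1\delta)$ pairs of $M^\pi$ lie in $M$ and have their product predicted correctly. This proves the first estimate of Lemma~\ref{lem:matching}.

We have $\E|M^\pi|=N/4$. By \eqref{eq:mean}, each string has $N/4+O(\delta N)$ unsampled bits in expectation whose posterior mean has magnitude at most $1/2$. These include all bits of $M$. Hence $\E|M|\le N/4+O(\delta N)$, and only $O(\delta N\log\frac1\delta)$ of these bits lie outside $M$ in expectation.

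Predict each coordinate of $\Xi$ by the sign of its posterior mean. By the last two paragraphs and \eqref{eq:aon}, the expected number of errors is $O(\delta N\log\frac1\delta)$. There are at most $2N$ coordinates, so concavity of $h$ gives $H(\Xi|\mathcal O)=O(\delta N\log^2\frac1\delta)$. Finally, $(\mathcal O,\Xi,A_M)$ determines $(A,B)$, and $H(AB|\mathcal O)=\Phi(1,1)-\Phi(\frac12,\frac12)=N/4+O(\delta N)$. Therefore
\[
H(A_M|\mathcal O\,\Xi)=H(AB|\mathcal O)-H(\Xi|\mathcal O)\ge N/4-O\big(\delta N\log^2\tfrac1\delta\big).
\]
This proves the second estimate. \hfill$\square$

\section{Proofs of lemmas in Section~\ref{sec:hard}}\label{app:hard}

\subsection{Proof of Lemma~\ref{lem:colors}}

Suppose that $b$ pairs of $\pi$ join bits of different colors. For each color, these pairs contain equally many $A$-bits and $B$-bits of that color. So we can pair them anew to obtain a color-preserving $\pi'$.

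A pair with colors $c,c'$ escapes the base sample and the color marks with probability $\frac14(1-ct)(1-c't)$. The sum of these probabilities over all pairs is a constant minus $\frac{t^2}8\sum(c-c')^2$. The expected rank of the base sample and the marks is therefore larger for $\pi$ than for $\pi'$, by at least $bt^2/8$.

The additional rank from edges and probes is $\rk(\cdot)$ for those forms, evaluated on the matching of escaped pairs. The matchings for $\pi$ and $\pi'$ differ in at most $2b$ pairs, and each pair is touched with probability $O(\eta)$. By the column-deletion argument before \eqref{eq:rank}, the expected additional ranks differ by $O(\eta b)$. Thus $H_\pi-H_{\pi'}\ge b\,(t^2/8-O(t^3))\ge0$ for small $t$. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:expand}}

Form a graph whose vertices are the $N$ pairs. Write $(c,x)$ for the pair containing bit $c$ of $A$ in use $x$. Each revealed sum is an edge. Call a set of vertices \emph{hidden} if none of their bits is revealed on its own. The rank of Eve's forms is $N$ minus the number of hidden components.

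Single bits are revealed independently of the edges. A probe reveals neither of its bits with probability $(1-\eta)^2+\theta\eta^2$. So a vertex set $S$ is hidden with probability
\begin{equation}\label{eq:hidden}
\rho(S)=\prod_{(c,x)\in S}\rho_c\prod_{\text{probes inside }S}\Big(1+\frac{\theta\eta^2}{(1-\eta)^2}\Big).
\end{equation}
Here $\rho_c=\frac14+O(t)$ depends only on the color, and the second product runs over the probes, in all uses, with both vertices in $S$.

First ignore the master edges. For each word, the possible path edges form $n$ disjoint paths with $L$ edges each. The path starting at $(b_1,x)$ visits $(b_2,x)$, then $(b_3,\pi_{b_3}^{-1}\pi_{b_2}x)$, and so on. By \eqref{eq:omega}, its two ends belong to the same probe exactly when $\omega_l$ fixes $x$. Components are subpaths or single master vertices. A component contains a probe only if it is a whole path with this property, and a given path is whole with probability $\eta^L$. The expected number of hidden components, divided by $n$, is therefore
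\begin{equation}\label{eq:paths}
\mathrm{const}+\eta^{L+2}4^{-2r}\Big(\sum_l\frac{\gamma_l}\Gamma\big(1-d(\omega_l)\big)+O(t)\Big),
\end{equation}
where ``const'' does not depend on $n$ or $\pi$.

Now add the master edges. Call a revealed master edge \emph{isolated} if no other revealed master edge meets its path or its master vertex. The expected number of revealed master edges that are not isolated is $O(n\eta^{2L})$, and each changes the count by at most one. Up to this error, we may add the effects that the master edges would have one at a time. The error is $O(n\eta^{L+3})$, because $L\ge3$.

Consider the edge from $(c,x)$ to $z=(c^*,x)$, and let $S$ be the component of $(c,x)$ without master edges. Adding this edge lowers the expected number of hidden components by
\[
\E\big[\rho(S)+\rho(\{z\})-\rho(S\cup\{z\})\big].
\]
If every $\theta$ were zero, this would not depend on $x$ or $\pi$. With probability $O(\eta)$ the set $S$ has more than one vertex, and then the coefficients $\theta$ contribute $O(\eta^2)$. Otherwise $S\cup\{z\}$ contains a probe exactly when $\pi_cx=\pi_{c^*}x$. By \eqref{eq:hidden}, the decrease equals
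\[
\mathrm{const}-4^{-2}\,4^{2-2r}\eta^2\big(\one\{\pi_cx=\pi_{c^*}x\}+O(t)\big).
\]
Multiply by the probability $\eta^L$ of the edge, sum over $c$ and $x$, and combine with \eqref{eq:paths}. This gives the formula of the lemma with an unspecified constant in place of $\ell_0$. For $n=1$ all terms $d(\cdot)$ vanish, so that constant is $\ell_0+O(\eta^{L+2}t)$. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:linear}}

Add a generator $z_J$ for each subset $J\subseteq\mathcal K$. For permutations $f,g$ put $\chi(f,g)=d(f)+d(g)-d(fg)$. Since $\supp(fg)\subseteq\supp f\cup\supp g$, this is at least the fraction of points moved by both. It is zero when the supports are disjoint. Define
\begin{align*}
\Upsilon&=\sum_{J\ne J'}\chi(z_J,z_{J'})+\sum_J\sum_{u\in J}\chi(z_J,u),\\
\Theta&=\sum_J\big(|J|+1+v(J)\big)d(z_J)-\sum_{u\in\mathcal K}\big(1-d(u)\big)-1-(|\mathcal K|+2)\Upsilon,
\end{align*}
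where the first sum in $\Upsilon$ is over ordered pairs. The quantity $\Theta$ has the form $v_0-\sum_l\gamma_ld(u_l)$. We show that its supremum is the sofic value.

Given an assignment of all the generators, remove from $\supp z_J$ the points moved by another $z_{J'}$ or by some $u\in J$. Call the remaining set $S_J$. These sets are disjoint, and the fractions removed add up to at most $\Upsilon$. Every coefficient of $d(z_J)$ in the first sum of $\Theta$ is at most $|\mathcal K|+2$. Hence
\[
\Theta\le\frac1n\sum_x\Big(\sum_J\one\{x\in S_J\}\big(|J|+1+v(J)\big)-|J(x)|-1\Big).
\]
If $x\in S_J$, then $J\subseteq J(x)$. The bracket equals $v(J(x))$ if $J=J(x)$. It is at most zero if the inclusion is strict, or if $x$ lies in no $S_J$. So $\Theta$ is at most the value of the assignment in the original test.

Conversely, take an assignment on $[n]$ for the original test, and let it act on the first coordinate of $[n]\times\{0,1\}$. Let $z_J$ flip the second coordinate exactly at those $x$ with $J(x)=J$. Then $\Upsilon=0$, and $\Theta$ equals the value of the assignment. \hfill$\square$

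\end{document}
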